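\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hel}{\mathrm H}
\newcommand{\ez}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Uniform gradient stability for the Sobolev inequality]{Gradient stability for the Sobolev inequality: optimal dependence on $n$ and $p$, and arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The deficit in the $p$-Sobolev inequality controls the squared $L^2$ distance between $|\nabla u|^{p/2-1}\nabla u$ and the corresponding field of an extremal. We prove that the best constant in this estimate is $np/(n+p')^2$, up to absolute factors, in the whole range $1<p<n$. We also prove the estimate for every norm on $\R^n$, with a constant independent of the norm. One ingredient is a quantitative Euclidean isoperimetric inequality with optimal dependence on the dimension.
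\end{abstract}

\maketitle

\section{Introduction}

A stability estimate for a sharp inequality involves a distance from the extremals, an exponent, and a constant. For the Sobolev inequality the first two were identified in \cite{BE,FZ}, and there has been recent progress on the third \cite{DEFFL,ZZ}. Here we find the size of the constant as a function of both parameters of the problem, and we show that sharp stability does not depend on the Euclidean structure.

\subsection{The Sobolev inequality}
Let $n\ge2$, $1<p<n$, $p'=\frac p{p-1}$ and $q=\frac{np}{n-p}$. Let $S$ be the largest constant such that the \emph{deficit}
$$\delta(u):=\|\nabla u\|_p^p-S^p\|u\|_q^p$$
is nonnegative on $\dot W^{1,p}(\R^n)$. By \cite{A,T,CNV}, the nonzero functions with $\delta(u)=0$ form the manifold $\M$ of the \emph{bubbles}
$$v_{a,b,x_0}(x)=a\bigl(1+b|x-x_0|^{p'}\bigr)^{-\frac{n-p}p},\qquad a\ne0,\quad b>0,\quad x_0\in\R^n .$$
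This remains true when $|\cdot|$ is any norm on $\R^n$ and gradients are measured in the dual norm $|\cdot|_*$, see \cite{CNV}.

\subsection{The stability question: the size of the constant}
Consider first the Euclidean norm. Bianchi and Egnell \cite{BE}, answering a question of Brezis and Lieb \cite{BL}, proved sharp stability for $p=2$. For other values of $p$, estimates with non-optimal exponents were obtained in \cite{CFMP,FN,N20}. Figalli and Zhang \cite{FZ} then showed that the best constant $\mathsf C_{n,p}$ in
\begin{equation}\label{FZ}
\frac{\delta(u)}{\|\nabla u\|_p^p}\ge \mathsf C_{n,p}\inf_{v\in\M}\biggl(\frac{\|\nabla u-\nabla v\|_p}{\|\nabla u\|_p}\biggr)^{\alpha},\qquad \alpha=\max\{2,p\},
\end{equation}
is positive, and that $\alpha$ cannot be lowered. Their proof uses compactness and gives no lower bound for $\mathsf C_{n,p}$.

Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} proved that $\mathsf C_{n,2}$ is of order $1/n$. Very recently, Zhou and Zou \cite{ZZ} proved that $c_p/n\le \mathsf C_{n,p}\le Cp/n$ for each fixed $p$, with an effective constant $c_p>0$. This does not determine the dependence on $p$, in particular when $p\to1$ or when $p$ is comparable to $n$.

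We measure the distance between $u$ and $v$ by
\begin{equation}\label{dist}
\cD(u,v):=\int_{\R^n}\Bigl||\nabla u|^{\frac p2-1}\nabla u-|\nabla v|^{\frac p2-1}\nabla v\Bigr|^2dx .
\end{equation}
For fixed $p$ this is comparable to $\int(|\nabla u|+|\nabla v|)^{p-2}|\nabla u-\nabla v|^2$. Such a remainder, with an unspecified constant, can be extracted from the proof in \cite{FZ}; see the discussion in \cite{FLY}. Our main result is the following.

\begin{thm}\label{main}
There are absolute constants $c,C>0$ such that, for all $n\ge2$ and $1<p<n$, the best constant $\mathsf K_{n,p}$ in
$$\delta(u)\ge \mathsf K_{n,p}\inf_{v\in\M}\cD(u,v)\qquad\forall\,u\in\dot W^{1,p}(\R^n)$$
satisfies
$$c\,\frac{np}{(n+p')^2}\le \mathsf K_{n,p}\le C\,\frac{np}{(n+p')^2}.$$
\end{thm}

\begin{cor}\label{cor}
With absolute constants $c,C>0$,
\begin{align*}
c\,\frac n{(n+p')^2}&\le \mathsf C_{n,p}\le C\,\frac n{(n+p')^2}&&\text{if }p\le2,\\
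c\,\frac{p\,2^{-p}}n&\le \mathsf C_{n,p}\le 2p\min\Bigl\{\frac1n,2^{-p}\Bigr\}&&\text{if }p\ge2 .
\end{align*}
In particular, $\mathsf C_{n,p}^{1/\alpha}$ and $\bigl(n/(n+p')^2\bigr)^{1/\alpha}$ agree up to absolute factors for all $1<p<n$.
\end{cor}

Thus the $1/n$ law of \cite{DEFFL,ZZ} holds with an absolute constant for $1+\frac1n\le p\le2$, and changes to $n(p-1)^2$ for smaller $p$. Nothing degenerates as $p\to n$. For large $p$ we determine the order of $\mathsf K_{n,p}$ and of $\mathsf C_{n,p}^{1/p}$, but that of $\mathsf C_{n,p}$ itself only within a factor $\min\{n,2^p\}$.

Now let $|\cdot|$ be any norm. Sharp stability is known for the Sobolev inequality with $p=1$ \cite{FMP10,FMP13} and for logarithmic Sobolev inequalities \cite{FvHT}. For $1<p<n$ the method of \cite{FZ,ZZ} is not available, because the energy need not have a second variation. For $v=v_{a,b,x_0}$ put $e_v:=-\operatorname{sgn}(a)\frac{x-x_0}{|x-x_0|}$, so that $\nabla v\cdot e_v=|\nabla v|_*$, and define
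\begin{equation}\label{dist2}
\cD(u,v):=\int_{\R^n}\Bigl(|\nabla u|_*^{\frac p2}-|\nabla v|_*^{\frac p2}\Bigr)^2+2|\nabla u|_*^{\frac p2}|\nabla v|_*^{\frac p2}\Bigl(1-\frac{\nabla u\cdot e_v}{|\nabla u|_*}\Bigr)\,dx .
\end{equation}
Both terms are nonnegative, and for the Euclidean norm we recover \eqref{dist}.

\begin{thm}\label{aniso}
There is $c(n)>0$ such that, for every norm on $\R^n$, every $1<p<n$, and every $u\in\dot W^{1,p}(\R^n)$,
$$c(n)(p-1)^2\inf_{v\in\M}\cD(u,v)\le\delta(u)\le 3p\inf_{v\in\M}\cD(u,v).$$
\end{thm}

No smoothness or strict convexity is assumed. The upper bound shows that the remainder is of the largest possible order. Theorem \ref{main} rests on the following estimate, for which we know no earlier proof; see \cite{FuMP} for a constant $C(n)$, and \cite{BBJ} for a dimension-free Gaussian result.

\begin{thm}\label{iso}
Let $B\subset\R^n$ be the Euclidean unit ball, and $E$ a set of finite perimeter with $|E|=|B|$. Then, with $C$ absolute,
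$$\min_{z\in\R^n}\biggl(\frac{|E\Delta(B+z)|}{|B|}\biggr)^2\le Cn\biggl(\frac{P(E)}{P(B)}-1\biggr).$$
\end{thm}

Two distant equal balls show that the factor $n$ is needed.

\begin{rem}\label{sharp}
We prove here the upper bounds in Theorem \ref{main} and Corollary \ref{cor}. First, for $p\le2$, H\"older's inequality gives $\|\nabla u-\nabla v\|_p^2\le C\cD(u,v)(\|\nabla u\|_p+\|\nabla v\|_p)^{2-p}$. For $p\ge2$ one has $\|\nabla u-\nabla v\|_p^p\le2^{p-2}\cD(u,v)$. Since $\inf_v\cD(u,v)\le\|\nabla u\|_p^p$, only bubbles with $\|\nabla v\|_p\le C\|\nabla u\|_p$ matter. Hence
\begin{equation}\label{CK}
\mathsf C_{n,p}\ge c\,2^{-p}\,\mathsf K_{n,p}.
\end{equation}
Now fix $v=v_{a,1,0}>0$ with $\|\nabla v\|_p=1$, and write $r=|x|$.

(a) Let $u=v+v(\cdot-z)$ with $|z|\to\infty$. Then $\|\nabla u\|_p^p\to2$ and $\delta(u)\to2(1-2^{-p/n})\le2p/n$. A bubble cannot keep a positive fraction of its energy in each of two balls of fixed radius whose distance diverges. So the infima over $\tilde v\in\M$ of $\cD(u,\tilde v)$ and of $\|\nabla u-\nabla\tilde v\|_p^p$ are at least $1-o(1)$. This gives $\mathsf K_{n,p}\le2p/n$ and $\mathsf C_{n,p}\le2^{\alpha/p}p/n$.

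(b) Let $p'\ge2n$ and $u_\ez(x)=v(e^\ez x_1,e^{-\ez}x_2,x_3,\dots,x_n)$. Jensen's inequality on the sphere gives $\delta(u_\ez)\le5\ez^2/n$ for small $\ez$. Also $u_\ez=v+\ez\varphi+o(\ez)$ in $\dot W^{1,p}$, where $\varphi=rv'(r)(x_1^2-x_2^2)/r^2$. Taking the part of a function that is even under $x\mapsto-x$ and odd under $x_1\leftrightarrow x_2$ is a contraction which fixes $\varphi$ and annihilates $T_v\M$. Therefore the distance from $u_\ez$ to $\M$ is $\ez\|\nabla\varphi\|_p+o(\ez)$.

We have $(rv')'=p'(1-n\theta/p)v'$ with $\theta=r^{p'}/(1+r^{p'})$. Under $|\nabla v|^pdx$, the variable $\theta$ has the law $\mathrm{Beta}(A,n-A)$ with $A=1+n/p'\in[1,\frac32]$. Its density is at most $Cn$ on $[0,\frac34]$, and $p/n\le\frac23$, so $|1-n\theta/p|$ has mean at least $c$. Since $|x_1^2-x_2^2|$ has mean $\frac4{\pi n}$ on the unit sphere, $\|\nabla\varphi\|_p\ge cp'/n$. Thus $\mathsf C_{n,p}\le Cn/p'^2$, and by \eqref{CK} the same bound holds for $\mathsf K_{n,p}$.

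(c) Let $p\ge2$, and let $u$ be radial with $u'=-v'$ on $(1,1+\ez)$ and $u'=v'$ elsewhere. If $\mu$ is the energy of $v$ in this annulus, the equation of $v$ gives $S\|u\|_q\ge\int|\nabla v|^{p-2}\nabla v\cdot\nabla u=1-2\mu$. So $\delta(u)\le2p\mu$. As $\ez\to0$ the closest bubbles tend to $v$ in $C^1_{\rm loc}$, so $\inf_{\tilde v}\|\nabla u-\nabla\tilde v\|_p^p\ge(2^p-o(1))\mu$. Hence $\mathsf C_{n,p}\le2p\,2^{-p}$.
\end{rem}

\subsection{Strategy of the proof}
We do not expand $\delta$ around a bubble. The coarea formula splits the deficit into three nonnegative parts: the deficit of the rearrangement $u^*$, the isoperimetric deficits of the level sets, and the oscillation of $|\nabla u|$ on each of their boundaries. We use them as follows.

(1) Each level set is close to a ball. We need this in a strong form, related to those in \cite{FJ,N16}. In the Euclidean case we adapt to sets the scheme of \cite{DEFFL}, namely a local estimate obtained by separating small and large perturbations, followed by a continuity argument in the spirit of Christ \cite{Ch}. The local estimate uses a calibration together with Fuglede's spectral gap \cite{Fu}. Calibrations were used for isoperimetric stability in \cite{HL}, and dual test fields and paths of polarizations also appear in \cite{ZZ}.

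(2) The function $u^*$ is close to a bubble. We start from the remainder in the transport proof of \cite{CNV}, as in \cite{CFMP}. We then apply the resulting estimate to the \emph{dual} inequality, which turns information on functions into information on gradients.

(3) The balls in (1) are almost concentric. We fix the center on one good level, and propagate the estimate by a differential inequality. Asymmetry has been differentiated along level sets in \cite{GMR}, for the Faber--Krahn inequality. Here we need a version with no loss in $n$ or $p$.

\subsection{Structure of the paper}
Sections \ref{sec:iso}, \ref{sec:rad}, and \ref{sec:lev} carry out these three steps, and Section \ref{sec:pf} completes the proofs. Two appendices contain elementary estimates in one variable.

\medskip
\noindent{\bf Notation.} The letters $c,C$ denote positive constants that may change from line to line. They are absolute unless we say otherwise. From now on $|\cdot|$ is a norm, $B_r$ is its ball of radius $r$ about $0$, $B=B_1$, $r=|x|$, and $\hat x=x/r$. We replace Lebesgue measure by its multiple $m$ with $m(B)=1$, and change $S$ accordingly. This multiplies $\delta$ and $\cD$ by the same factor. In polar coordinates $dm=nr^{n-1}dr\,d\sigma(\hat x)$, where $\sigma$ is a probability measure on $\partial B$. We put
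$$[s]:=\max\{-1,\min\{s,1\}\}\ \text{ (where indicated)},\qquad \Psi(s):=s^p-ps+p-1\ge0\quad(s\ge0).$$
For nonnegative $F_1,F_2\in L^1(\R)$ we write $\Hel(F_1,F_2):=\|\sqrt{F_1}-\sqrt{F_2}\|_2$.

\section{Sharp isoperimetric estimates}\label{sec:iso}

For a set $E$ of finite perimeter, let $\nu$ be the outer normal scaled so that $|\nu|_*=1$. Let $dP$ be the boundary measure such that $\int_E\dv X\,dm=\int_{\partial E}X\cdot\nu\,dP$, and let $P(E)$ be its mass. The isoperimetric (Wulff) inequality reads $P(E)\ge n\,m(E)^{1-1/n}$. Put
$$\nu_r:=\nu\cdot\hat x\in[-1,1],\qquad \Exc(E;A):=\int_{\partial E\cap A}(1-\nu_r)\,dP,\qquad \Exc(E):=\Exc(E;\R^n).$$
When $m(E)=1$ we set $U:=(n-1)|1-\frac1r|$ and $N(A):=\int_{(E\Delta B)\cap A}U\,dm$, and we define
$$D:=\frac{P(E)}n-1,\qquad a:=m(E\setminus B),\qquad \gamma:=\frac{N(\R^n)}n,\qquad \gamma_1:=\int_{E\Delta B}\min\{1,n|\log r|\}\,dm .$$
Since $\dv\hat x=\frac{n-1}r$, we have $0\le\int_{\partial E}\nu_r\,dP=n(1-\gamma)$. Also $2a\le Cs+\gamma_1/s$ for $0<s\le1$. Hence
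\begin{equation}\label{basic}
\Exc(E)=n(D+\gamma),\qquad \gamma\le1,\qquad ca^2\le\gamma_1\le2 .
\end{equation}
At a point where an outgoing ray enters $E$ we have $1-\nu_r\ge|\nu_r|$. So, by the area formula,
\begin{equation}\label{rays}
\sigma\bigl(\{\text{directions whose ray enters $E$ at a point of }A\}\bigr)\le \Exc(E;A)\,\sup_Ar^{1-n}.
\end{equation}

\begin{prop}\label{propiso}
If $E$ is a bounded polyhedral set with $m(E)=1$, then
$$\text{\rm(i)}\quad\gamma+\gamma_1\le C(nD+a^2),\qquad\qquad\text{\rm(ii)}\quad\min_z a(E-z)^2\le CnD .$$
The constant $C$ is absolute for the Euclidean norm, and depends only on $n$ for any other norm.
\end{prop}

Theorem \ref{iso} follows from (ii) by approximation. Note also that (i), (ii), and \eqref{basic} give $\min_z\Exc(E-z)\le C(n)D$ for every norm. This is the quadratic estimate expected in \cite{N16}, and proved in \cite{N16,DM} for elliptic and for crystalline norms.

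By \eqref{basic}, it is enough to prove (i) when $a\le a_0$, for a small constant $a_0$.

\subsection{The Euclidean norm}
We use the variable $y=r^{(n-1)/2}$. Then $dm=k\,yr\,dy\,d\sigma$ with $k=\frac{2n}{n-1}\in[2,4]$, and $\gamma_1$ is comparable to $\int_{E\Delta B}\min\{1,|y-1|\}\,dm$. Small absolute constants $h_0,y_1,\ez,a_0$ will be fixed in this order. Assume $a\le a_0$.

By averaging, there is $h\in[h_0,2h_0]$ such that
\begin{equation}\label{layer}
\mu:=m\bigl((E\Delta B)\cap\{h<|y-1|<h+\ez\}\bigr)\le C\ez h_0^{-2}\gamma_1 .
\end{equation}
Put $y_\pm=1\pm h$, $A_-=\{y<y_-\}$, $A_0=\{y_-<y<y_+\}$, and $A_+=\{y>y_+\}$. For $i\in\{-,0,+\}$ write $X_i=\Exc(E;A_i)$ and $N_i=N(A_i)$. By \eqref{basic}, $nD=\sum_i(X_i-N_i)$.

\smallskip
\noindent$\bullet$ {\it Step 1: the shell.}
Define $f(\hat x):=\int_{y_-}^{y_+}(1_E-1_B)\,dy$, so that $|f|\le h$. Let $\bar f$ be its mean, $f_l$ its spherical harmonic component of degree $l$, and $\Pi f=\bar f+f_1$.

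Solve $-\Delta\zeta=f-\bar f$ on the sphere. Then $|\nabla\zeta|\le Ch$. For $n=2$ this follows by direct integration. For $n\ge3$ it follows by integrating in $s$ the heat semigroup bound $|\nabla e^{s\Delta}f|\le s^{-1/2}e^{-(n-2)s/2}\|f\|_\infty$, a standard consequence of $\mathrm{Ric}=n-2$ \cite{BGL}.

The set $E'=(E\cup A_-)\setminus A_+$ has $\Exc(E')=X_0$. The tangential field $Y=-4y^{-1}\nabla\zeta(\hat x)$ satisfies
$$Y\cdot\nu\le|Y|\sqrt{1-\nu_r^2}\le(1-\nu_r)\bigl(1+\tfrac14|Y|^2\bigr)+\tfrac12|Y|^2\nu_r .$$
We integrate this over $\partial E'$ and use the divergence theorem between $\partial E'$ and $\partial B$. Since $\dv Y=4(f-\bar f)/(yr)$ and $\dv(|Y|^2\hat x)=0$,
$$(1+Ch^2)X_0\ge4k\|f-\bar f\|_2^2-8n\|\nabla\zeta\|_2^2=\sum_{l\ge1}\Bigl(4k-\frac{8n}{l(l+n-2)}\Bigr)\|f_l\|_2^2\ge2k\|f-\Pi f\|_2^2 .$$
In $A_0$ we have $U\,dm\le(1+Ch)\,2k|y-1|\,dy\,d\sigma$. The integral of $2|y-1||1_E-1_B|$ over $(y_-,y_+)$ equals $f^2$ on rays that do not enter $E$ in $A_0$, and is at most $2h^2$ on the others. By \eqref{rays},
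$$N_0\le(1+Ch)k\|f\|_2^2+Ch^2X_0\le\bigl(\tfrac12+Ch\bigr)X_0+C\|\Pi f\|_2^2 .$$
Fixing $h_0$ small, we get
\begin{equation}\label{shell}
X_0-N_0\ge c\bigl(N_0+\|f\|_2^2\bigr)-C\|\Pi f\|_2^2 .
\end{equation}

\noindent$\bullet$ {\it Step 2: two maps that decrease the excess.}
Let $H=A_-\setminus E$. Consider either $F=E\cap A_+$ with $\tilde y=y-y_+$, or $F=H\cap\{y>y_1\}$ with $\tilde y=y_1(y_--y)$. Let $\tilde F$ be the image of $F$ under $(y,\hat x)\mapsto(\tilde y,\hat x)$. In both cases $j:=\tilde y/y\le1$ and $m(\tilde F)\le a$.

The map multiplies the radial component of an area vector by $j^2$ in modulus, and the tangential component by at most $j$. In the second case it reverses the radial direction, which compensates for $\nu_F=-\nu_E$. So the pull-back to $\partial E$ of the excess density of $\tilde F$ is at most
$$\sqrt{j^4\nu_r^2+j^2(1-\nu_r^2)}-j^2\nu_r\le1-\nu_r .$$
After squaring, this inequality reads $(1-j^2)(1-\nu_r)^2\ge0$. The spheres $\{y=y_\pm\}$ collapse to the origin, and the part of $\partial F$ on $\{y=y_1\}$ becomes a piece of sphere with $\nu_r=1$. Hence $\Exc(\tilde F)\le X_\pm$, respectively.

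With $L=\log(1/a_0)$, the isoperimetric inequality gives $P(\tilde F)\ge(n+L)m(\tilde F)$. Set $\phi(y):=yr=y^{\frac{n+1}{n-1}}$ and $\phi_1(y):=(n-1)(\phi(y)-y)$. We obtain
\begin{equation}\label{collapse}
X_\pm\ge\int_{\tilde F}\Bigl(n-1+L-\frac{n-1}r\Bigr)dm=k\iint_F\bigl(L\phi(\tilde y)+\phi_1(\tilde y)\bigr)\Bigl|\frac{d\tilde y}{dy}\Bigr|\,dy\,d\sigma .
\end{equation}

\noindent$\bullet$ {\it Step 3: the outer and inner regions.}
The function $\phi_1$ is convex. For $y\ge1$ we have $U\,dm=k\phi_1\,dy\,d\sigma$ and $\phi_1'=2r+(n-1)(r-1)\le2r(1+\log y)\le2\phi$. So \eqref{collapse} gives, for $L$ large in terms of $\ez$,
\begin{equation}\label{outer}
X_+-N_+\ge\int_{E\cap A_+}\bigl(L(1-y_+/y)^3-4\bigr)dm\ge m(E\cap A_+)-5\mu .
\end{equation}
Next, let $r_-$ be the radius of $A_-$. Apply the divergence theorem on $H$ to $2(1-r/r_-)\hat x$, whose divergence is at least $2U-C$. Since $2\max\{-\nu_r,0\}\le1-\nu_r$, we find $X_-\ge\int_H(2U-C)\,dm$. Moreover $\phi_1(\tilde y)\ge2\tilde y\log\tilde y\ge-1$, so \eqref{collapse} gives
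$$X_-\ge\int_{H\cap\{y>y_1\}}\bigl(c(y_1)L(y_--y)^3-C(y_1)\bigr)dm .$$
We add these two bounds with weights $\frac34$ and $\frac14$. As $U\ge2\log(1/y)$, we can fix $y_1$ so that $U/4\ge C+1$ for $y\le y_1$. For $L$ large in terms of $\ez$ it follows that
\begin{equation}\label{inner}
X_--N_-\ge\tfrac14N_-+m(H)-C\mu ,
\end{equation}
with $C$ independent of $\ez$. We sum \eqref{shell}, \eqref{outer}, \eqref{inner}, fix $\ez$ so that \eqref{layer} can be absorbed, and then fix $a_0$. The result is
\begin{equation}\label{local}
\gamma+\gamma_1+\|f\|_2^2\le C\bigl(nD+\|\Pi f\|_2^2\bigr).
\end{equation}
Affine functions on the sphere satisfy $\|\cdot\|_4\le C\|\cdot\|_2$. By duality, for every $g$,
\begin{equation}\label{proj}
\|\Pi g\|_2^2\le C\|g\|_{4/3}^2\le C\|g\|_1\|g\|_2 .
\end{equation}
Since $\|f\|_1\le Ca$, (i) follows from \eqref{local} and \eqref{proj}.

\smallskip
\noindent$\bullet$ {\it Step 4: proof of (ii).}
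Let $\gamma_*(E)=\min_z\gamma_1(E-z)$, and translate so that the minimum is at $z=0$. Up to an additive constant, $\gamma_1(E-z)$ is the integral over $E$ of the truncation $[\,n\log|x-z|\,]$. Differentiating in $z$, we see that
$$g(\hat x):=\int(1_E-1_B)\,1_{\{n|\log r|<1\}}\,y\,dy$$
has no component of degree one. We have $|f-g|\le C$ and $\|f-g\|_1\le C\gamma_1$. In the same way, $m(E)=1$ gives $|\bar f|\le C\gamma_1$. By \eqref{proj}, $\|\Pi f\|_2^2\le C\gamma_1^{3/2}$. So \eqref{basic} and \eqref{local} provide an absolute $\ez_1>0$ such that
\begin{equation}\label{small}
\gamma_*(E)\le\ez_1\quad\Longrightarrow\quad\gamma_*(E)\le CnD(E).
\end{equation}

Suppose instead that $\gamma_*(E)>\ez_1$. Polarization with respect to a half-space preserves volume and polyhedrality, and does not increase perimeter. A suitable sequence of iterated polarizations of $E$ converges in $L^1$ to a ball \cite{BS,VS}. Each polarization is reached along an $L^1$-continuous path of polarizations, by sliding the half-space from a position where it contains the set. As $\gamma_*$ is $L^1$-continuous, we find a polyhedral set $E''$ with $\gamma_*(E'')=\ez_1$ and $D(E'')\le D(E)$. Then \eqref{small} gives $nD(E)\ge c\ez_1\ge c\gamma_*(E)$. In both cases (ii) follows from \eqref{basic}.\qed

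\subsection{Arbitrary norms}
In this subsection constants depend on $n$. Part (ii) is the quantitative Wulff inequality of Figalli, Maggi, and Pratelli \cite[Theorem 1.1]{FMP10}, so we prove (i). By approximation and John's theorem, we may assume that the norm is smooth, strictly convex, and within a factor $\sqrt n$ of the Euclidean one. Let $X=\Exc(E)$. Since $\gamma_1\le C\gamma$, by \eqref{basic} it suffices to show that
\begin{equation}\label{goal}
n\gamma\le\tfrac34X+Ca^2\qquad\text{when }a\le a_0(n).
\end{equation}

\noindent$\bullet$ {\it Step 1: reduction to an annulus.}
Let $A=\{\frac12<r<2\}$ and $f(x):=\int_{1/2}^2|1_E-1_B|(s\hat x)\,ds$. Distinguishing rays according to whether they enter $E$ in $A$, we get from \eqref{rays}
$$N(A)\le C\|f\|_{L^2(A)}^2+C\|f\|_{L^2(A)}X^{1/2}.$$
Apply the divergence theorem on $B\setminus E$ to $\phi(r)\hat x$, where $\phi$ decreases from $1$ to $0$ on $[\frac12,\frac34]$. This gives $N(B_{1/2})\le\frac12X+CN(A)$. If instead $\phi$ increases from $0$ to $1$ on $[\frac32,2]$, then $\int_{\partial E}\phi\,dP\le X+\int_E\dv(\phi\hat x)\,dm$. The $BV$ Sobolev inequality for $\phi1_E$ then gives
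$$m(E\setminus B_2)^{1-1/n}\le CX+Cm(E\setminus B_{3/2})\le C(X+\gamma)\le CX .$$
Hence $N(\R^n\setminus B_2)\le Ca^{1/n}X$. Therefore \eqref{goal} follows once we prove that
\begin{equation}\label{compact}
\|f\|_{L^2(A)}^2\le CRX+CR^{-2n}a^2\qquad\text{for all }0<R\le c .
\end{equation}

\noindent$\bullet$ {\it Step 2: proof of \eqref{compact}.}
Let $Q=Q(z,R)$ be a Euclidean ball with $z\in A$. Let $\hat Q\subset\partial B$ be its radial projection, and put $X_Q=\Exc(E;\{x\in A:\hat x\in\hat Q\})$. For a unit vector $e$ let $b=e\cdot\nabla|x|$, so that $r\,\partial_e\hat x=e-b\hat x$. Then
$$|\partial_ef|(Q)\le CR\int_{\partial E\cap A\cap\{\hat x\in\hat Q\}}|\nu\cdot(e-b\hat x)|\,dP .$$
For $0<h\le1$, the numbers $d_\pm=|\hat x\pm he|-(1\pm hb)$ are nonnegative, and $d:=d_++d_-\le Ch$. Moreover
$$\pm h\,\nu\cdot(e-b\hat x)\le|\hat x\pm he|-(1\pm hb)\nu_r=d_\pm+(1\pm hb)(1-\nu_r)\le d\,\nu_r+C(1-\nu_r).$$
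Along a ray, the signed sum of $r^{n-1}$ over the crossings of $\partial E\cap A$ is at most $2^{n-1}$. So the term $d\,\nu_r$ contributes at most $C\int_{\hat Q}d\,d\sigma$ to the integral.

By homogeneity and convexity, $d(\hat x)\le|x+2he|+|x-2he|-2|x|$ for $1\le r\le2$. The right-hand side has integral at most $Ch^2$ on each line parallel to $e$. Integrating over $\{\hat x\in\hat Q,\ 1\le r\le1+R\}$, we get $\int_{\hat Q}d\,d\sigma\le Ch^2R^{n-2}$.

Let $f_Q$ be the mean of $f$ on $Q$, and $o(z,R)$ the mean of $|f-f_Q|$ on $Q$. Poincar\'e's inequality now yields $o\le C(R^{2-n}X_Q/h+h)$. The choice $h=c\,o$ gives $o^2\le CR^{2-n}X_Q$, and hence $\|o(\cdot,R)\|_{L^2(A)}^2\le CRX$. Summing over the scales $2^{-i}R$, we obtain $\|f-f_{Q(\cdot,R)}\|_{L^2(A)}\le C\sqrt{RX}$. Since $f_Q\le CR^{-n}a$, this proves \eqref{compact}.\qed

\section{Radial stability}\label{sec:rad}

For $0<A<n$ let $G_A=e^{-W}$ be the probability density on $\R$ proportional to $e^{Ap't}(1+e^{p't})^{-n}$. With $\theta(t)=e^{p't}/(1+e^{p't})$ we have
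$$W'=p'(n\theta-A),\qquad W''=np'^2\theta(1-\theta).$$
Let $w_A(t)=\min\{\int_{-\infty}^tG_A,\int_t^\infty G_A\}$. A positive continuous probability density $F$ is called \emph{$\eta$-close to $G_A$} if the following two conditions hold:
\begin{itemize}
\item the increasing map $T$ with $T_\#G_A=F$ satisfies $|T'-1|\le\frac1{30}$ on $\{w_A\ge\eta\}$;
\item $\Hel(F,G_A(\cdot-t_0))^2\le\eta$ for some $t_0\in\R$.
\end{itemize}

For a radial decreasing function $u$, put $\psi(t)=(ne^{nt})^{1/p}|u'(e^t)|$. Then $\|\psi\|_p=\|\nabla u\|_p$ and
$$\cK\psi(t):=\int_t^\infty e^{\frac nq(t-s)}\psi(s)\,ds=n^{1/p}e^{nt/q}u(e^t).$$
So $\cK:L^p(\R)\to L^q(\R)$ has norm $\|\cK\|=n^{1/n}/S$. The bubble gives an extremal $\psi_0$ such that $(\cK\psi_0)^q$ and $\psi_0^p$ are multiples of
$$G:=G_{n/p'}\qquad\text{and}\qquad\omega_0:=G_{A_0},\quad A_0:=1+n/p',$$
respectively.

\begin{prop}\label{proprad}
Let $\psi\in L^p(\R)$ be positive and continuous, with $\|\cK\psi\|_q=1$ and $\|\cK\|^p\|\psi\|_p^p\le1+\delta$. Then $F=(\cK\psi)^q$ is $C\eta$-close to $G$, where $\eta=\frac{n+q}p\,\delta=\frac{nq}{p^2}\,\delta$.
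\end{prop}

\begin{proof}
Normalize $\psi_0$ by $(\cK\psi_0)^q=G$. In this proof $W$ and $w$ are those of $G$.

\smallskip
\noindent$\bullet$ {\it Step 1: an identity for the deficit.}
Let $T_\#G=F$, and set $Y=1/T'=F(T)/G$ and $\zeta=Y^{1-1/n}-1$. Define $\beta>0$ by $\psi(T)^pT'=\beta^p\psi_0^p$. Since $F'/F=n-q\psi/\cK\psi$ and $q\psi_0/\cK\psi_0=np'\theta$,
$$Y'=n-np'\theta\beta Y^{1/n}-n(1-p'\theta)Y .$$
With $h=(n-1)p'\theta$ and $b=n-h$, this becomes
\begin{equation}\label{ode}
\zeta'=\Theta-b\zeta+h(1-\beta),\qquad \Theta:=\zeta+(n-1)(Y^{-1/n}-1)\ge\zeta-\log(1+\zeta).
\end{equation}
In particular $\Theta\ge c\chi$, where $\chi:=\min\{1,\zeta^2\}$.

Let $g$ be the probability density proportional to $e^{nt}(1+e^{p't})^{1-n}$. Then $g'=bg$, so $\int hg=n$. Comparing normalizations, we get
\begin{equation}\label{weights}
hg=n\omega_0,\qquad G=\tfrac{n-1}n\,q(1-\theta)g .
\end{equation}
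Thus $(\zeta g)'=\Theta g+n(1-\beta)\omega_0$. The first term is nonnegative and the second is integrable, so $\zeta g$ has limits at $\pm\infty$. They are nonnegative because $\zeta\ge-1$. A positive or infinite limit would force $T'$ to decay exponentially, whereas $T(\R)=\R$. So both limits vanish. Since $\int\beta^p\omega_0\le1+\delta$, we conclude that
\begin{equation}\label{raddef}
\int\Psi(\beta)\,\omega_0+\frac pn\int\Theta g=\int(\beta^p-1)\,\omega_0\le\delta .
\end{equation}

\noindent$\bullet$ {\it Step 2: we show that $\int\chi G\le C\eta$.}
On $\{p(1-\theta)\le2\}$ this follows from \eqref{weights} and \eqref{raddef}. The complement $Z$ is empty unless $p>2$, and then it is a left half-line. On $Z$ we have
$$b\ge np'\bigl(1-\theta-\tfrac1p\bigr)\ge\tfrac n2(1-\theta)\ge\tfrac np,\qquad h\le n,\qquad G\le\tfrac{2q}n\,bg=\tfrac{2q}n\,g' .$$
Integrating $(\zeta g)'$ and using \eqref{raddef} and \eqref{B3}, we get
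$$|\zeta|\le C\frac{n\delta}{pg}+Cz,\qquad z(t):=\frac1{p\,g(t)}\int_{-\infty}^thg\sqrt{\Psi(\beta)} .$$
By Cauchy--Schwarz, $z^2g\to0$ at $-\infty$, and
$$(z^2g)'\le-\tfrac12bz^2g+\frac{2h^2g\,\Psi(\beta)}{p^2b}\le-\tfrac12z^2g'+\frac{2n}p\Psi(\beta)\,\omega_0\qquad\text{on }Z .$$
So $\int_Zz^2g'\le4n\delta/p$. Also $\int_Z\min\{1,K/g\}^2g'\le2K$ for every $K\ge0$. Therefore $\int_Z\chi G\le Cq\delta/p\le C\eta$.

\smallskip
\noindent$\bullet$ {\it Step 3: we show that $w\chi\le C\eta$ everywhere.}
By Lemma \ref{lemA}(i), $w(1+|W'|+\sqrt{W''})\le CG$. Both $|b|$ and $p(1-\theta)$ are at most $1+|W'|$, and $W''\ge p'h(1-\theta)$. With \eqref{weights}, this gives
$$w|b|\le CG,\qquad w\le C\frac qp\,g,\qquad wh\le C\frac{nq}p\,\omega_0,\qquad\frac{w^2h^2}G\le C\frac{nq}{p'}\,\omega_0 .$$
Let $\chi_\pm=\chi1_{\{\pm\zeta>0\}}$. By \eqref{ode}, $\pm\chi_\pm'\le2\Theta+2|b|\chi+2h\sqrt\chi\,(1-\beta)_+$. We integrate $(w\chi_+)'$ from $-\infty$ and $(w\chi_-)'$ from $+\infty$. Using $|w'|=G$ and \eqref{B3}, we obtain
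$$\sup w\chi\le C\int\Bigl(\chi G+w\Theta+\frac{wh}p\Psi(\beta)+\frac{w^2h^2}{p(p-1)G}\Psi(\beta)\Bigr)\le C\eta .$$

\noindent$\bullet$ {\it Step 4: conclusion.}
On $I=\{w\ge C\eta\}$ we have $|\zeta|\le\frac1{100}$, so $|T'-1|\le3|\zeta|\le\frac1{30}$. If $I$ is empty, the bound on $\Hel$ is trivial. Otherwise let $\tilde T$ be the continuous map equal to $T$ on $I$ and with slope $1$ outside. The densities $\tilde T_\#G$ and $F$ agree on $T(I)$ and have mass at most $C\eta$ elsewhere. By Step 2, $\int(\tilde T'-1)^2G\le C\eta$, and Lemma \ref{lemA}(ii) finishes the proof.
\end{proof}

\begin{cor}\label{dual}
Let $\psi\ge0$ satisfy $\|\cK\psi\|_q=\|\cK\|$ and $\|\psi\|_p^p\le1+\delta$, and assume that $\eta:=\frac{n+p'}p\,\delta\le1$. Then there is a probability density $\omega$ which is $C\eta$-close to $\omega_0$ and satisfies $\int\psi\,\omega^{1/p'}\ge1$.
\end{cor}

\begin{proof}
Let $f=(\cK\psi/\|\cK\|)^{q-1}$, so that $\|f\|_{q'}=1$. We may assume that $f>0$, which is the only case used below. Put $M=\|\cK^*f\|_{p'}\le\|\cK\|$ and $\omega=(\cK^*f/M)^{p'}$. Since $\int\psi\,\cK^*f=\|\cK\|$, we have
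$$1\le\frac{\|\cK\|}M=\int\psi\,\omega^{1/p'}\le(1+\delta)^{1/p}.$$
Now $\frac1{q'}-\frac1{p'}=\frac1n$, so $(q',p')$ is again a pair of Sobolev exponents in dimension $n$. The substitution $\tilde t=-p't/q$ turns $\cK^*$ into a multiple of the operator $\cK$ of this pair, and $\omega_0$ into its density $G$. Closeness is unaffected by the substitution. As $q'\delta/p\le n\delta/p\le1$, we have $(\|\cK\|/M)^{q'}\le1+Cq'\delta/p$. The claim follows from Proposition \ref{proprad} for the pair $(q',p')$, applied to $f$.
\end{proof}

\section{Level sets}\label{sec:lev}

In this section and the next, constants are absolute for the Euclidean norm and depend only on $n$ otherwise. The norm affects them only through Proposition \ref{propiso}.

Let $u\in\dot W^{1,p}$ be positive, locally piecewise affine, and vanishing at infinity, with $\nabla u\ne0$ a.e. We assume that
$$S\|u\|_q=1,\qquad\delta:=\delta(u)>0,\qquad\eta:=\frac{n+p'}p\,\delta\le\eta_0,$$
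where $\eta_0$ is a small constant. Since $pp'=p+p'$, we have $p'\delta\le\eta$.

Write $u=u^*(\rho)$, where $\rho(x)=m(\{u>u(x)\})^{1/n}$. The function $u^*$ is positive and locally bi-Lipschitz on $(0,\infty)$. Let $\psi$ be associated with $u^*$ as in Section \ref{sec:rad}. Then $\cK\psi>0$, $\|\cK\psi\|_q=\|\cK\|$, and $\|\psi\|_p\ge1$.

The sets $E_t=\{\rho<e^t\}$ are bounded and polyhedral. We denote by $D,a,\gamma,\gamma_1$ the quantities of Section \ref{sec:iso} for $e^{-t}E_t$, as functions of $t$. Put
$$V:=\frac1{|\nabla\rho|_*},\qquad\langle f\rangle(t):=\frac1{ne^{(n-1)t}}\int_{\partial E_t}f\,dP .$$
The coarea formula reads $\int f\,dm=\int\langle fV\rangle\,ne^{nt}dt$. For a.e.\ $t$ we have
$$\langle V\rangle=1,\qquad\langle1\rangle=1+D,\qquad\langle1-\nu_r\rangle=D+\gamma .$$
In particular $1+\delta=\int\psi^p\langle V^{1-p}\rangle\,dt$, and therefore
\begin{equation}\label{PS}
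\int\bigl(\langle V\Psi(1/V)\rangle+pD\bigr)\psi^p\,dt=1+\delta-\|\psi\|_p^p\le\delta .
\end{equation}
So $\|\psi\|_p^p\le1+\delta$. Let $\omega$ be given by Corollary \ref{dual}, and set
$$\beta:=\psi\,\omega^{-1/p},\qquad R:=\langle V\Psi(\beta/V)\rangle+\Psi(\beta).$$
We have $\langle V\Psi(\beta/V)\rangle+p\beta D=\beta^p\langle V^{1-p}\rangle-p\beta+p-1$ and $\int\beta\omega\ge1$. Hence
\begin{equation}\label{cost}
\int(R+p\beta D)\,\omega\,dt\le2\delta .
\end{equation}
By \eqref{B1}, $\Hel(\psi^p,\omega)^2\le2p'\delta$. After a dilation of $u$ preserving $\|u\|_q$, we may thus assume that
\begin{equation}\label{three}
\Hel(\psi^p,\omega_0)^2+\Hel(\omega,\omega_0)^2\le C\eta .
\end{equation}

\subsection{A common center}
Translating $u$ does not change $\psi,\omega,\beta,D$, or $R$.

\begin{prop}\label{center}
After a translation of $u$, the function
$$\mathcal E(t):=\min\Bigl\{1,\ \frac{n+p'}n\,(a^2+nD)+\bigl\langle(\sqrt V-1)^2\bigr\rangle\Bigr\}$$
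satisfies $\int\mathcal E\,\omega_0\,dt\le C\eta$.
\end{prop}

\begin{proof}
If $0\le f\le1$, then $\int fF_1\le2\int fF_2+2\Hel(F_1,F_2)^2$. By \eqref{three}, we may therefore integrate each term of $\mathcal E$, truncated at $1$, against $\psi^p$ or against $\omega$. The terms containing $D$ and $V$ are controlled by \eqref{PS} and \eqref{B2}.

Let $T$ be the increasing map with $T_\#\omega_0=\omega$. Then $|T'-1|\le\frac1{30}$ on an interval $I=\{w_{A_0}\ge C\eta\}$, and it remains to prove that
\begin{equation}\label{aim}
\int_Ia(T)^2\,\omega_0\le C\,\frac np\,\delta .
\end{equation}

\noindent$\bullet$ {\it Step 1: differential inequalities, for any choice of the origin.}
Let $\tilde\rho$ be $\max\{\rho,r\}$ or $\min\{\rho,r\}$, and $\tilde V=1/|\nabla\tilde\rho|_*$. The set $\{\tilde\rho<e^t\}$ has measure $e^{nt}\mu$, with $\mu=1-a$ or $\mu=1+a$, respectively. For $\lambda\ge1$, Young's inequality gives
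$$p\beta(\lambda^{p-1}-1)\le\tilde V\Psi(\beta/\tilde V)+(p-1)(\lambda^p-1)\tilde V .$$
We integrate this over $\{\tilde\rho=e^t\}$ and divide by $ne^{(n-1)t}$. For a.e.\ $t$, this surface consists of a part of $\partial E_t$ where $\tilde V=V$, and a part of $\partial B_{e^t}$ where $\tilde V=1$. By the isoperimetric inequality and the coarea formula,
\begin{equation}\label{master}
p\beta(\lambda^{p-1}-1)\mu^{1-1/n}\le R+(p-1)(\lambda^p-1)\bigl(\mu+\mu'/n\bigr)\qquad\forall\,\lambda\ge1 .
\end{equation}
Let $X=\mu+\mu'/n\ge0$ and $Q=\min\{\beta,1\}\mu^{1-1/n}\le2$. If $X<Q$, the choice $\lambda=Q/X$ gives $R\ge X\Psi(Q/X)\ge\frac{p(p-1)}{2Q}(Q-X)^2$. With \eqref{B3}, we deduce that
$$\mu^{1-1/n}-\mu-\frac{\mu'}n\le CR_1,\qquad R_1:=\sqrt{\frac R{p(p-1)}}+\frac Rp .$$
For $\mu=1-a$ this gives $a'\le CnR_1$. For $\mu=1+a$ it gives $-a'\le\mu\log\mu+CnR_1\le(2\log2)a+CnR_1$.

In the rest of the proof we compose $a,\beta,D,R,R_1$ with $T$, keeping their names. Then \eqref{cost} holds with $\omega_0$ in place of $\omega$. With $L:=\sqrt{(p-1)/n}\le1$, we have on $I$
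\begin{equation}\label{diff}
a'\le CnR_1,\qquad-a'\le\tfrac32a+CnR_1,\qquad Ln\,aR_1\le a\sqrt{nR/p}+nR/p .
\end{equation}

\noindent$\bullet$ {\it Step 2: a reference interval.}
Let $A_1=A_0-3/p'$, so that $\omega_1:=G_{A_1}$ is a multiple of $e^{-3t}\omega_0$. Since $n+p'\ge4$, we have $A_1\ge A_0/4$. Also $n-A_1=2+\frac{n-3}p\ge\frac n{2p}$. By Lemma \ref{lemA}(i), $w_{A_1}\le CL\omega_1$. As $\omega_1$ is unimodal, its mode and its quantiles of orders $\frac18,\frac14,\frac12$ are within distance $CL\le C$ of one another.

Let $J=[t_1,t_2]$ be the interval between the last two quantiles, and put
$$j:=\int_J\omega_0,\qquad\Omega(t):=\int_{-\infty}^te^{3(t-s)}\omega_0(s)\,ds=\frac{\omega_0(t)}{\omega_1(t)}\int_{-\infty}^t\omega_1 .$$
Since $t_2$ is the median of $\omega_1$, we also have $\Omega(t_2)=\int_{t_2}^\infty e^{3(t_2-s)}\omega_0\,ds$. These facts give
\begin{equation}\label{Omega}
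\Omega\le CL\omega_0\ \text{ on }(-\infty,t_2],\qquad\qquad cj\le w_{A_0}\le\Omega\le Cj\ \text{ on }J .
\end{equation}

If $p\le\frac34n$, then $n-A_0\ge\frac n{4p}$, so also $w_{A_0}\le CL\omega_0$. The mode of $G_A$ is given by $e^{p't}=A/(n-A)$. Hence in this case the modes of $\omega_0$ and $\omega_1$, and so their medians, are within distance $C$. It follows that $\Omega(t_2)\ge c$, and thus $j\ge c$.

\smallskip
\noindent$\bullet$ {\it Step 3: choice of the center.}
By \eqref{cost} and \eqref{B1}, the set $\{\beta<\frac12\}$ has $\omega_0$-measure at most $C\eta$. Let $C_1$ be large. Every interval $J'$ of $\omega_0$-measure $j'\ge C_1\eta$ then contains a point $t_0$ with $D(t_0)\le C\delta/(pj')$. By Proposition \ref{propiso}(ii), we can translate $u$ so that $a(t_0)^2\le Cn\delta/(pj')\le\frac14$.

If $j\ge C_1\eta$, we take $J'=J$, which lies in $I$ by \eqref{Omega}. Otherwise $p>\frac34n$, provided $\eta_0$ is small. We then take for $J'$ the interval between the quantiles of $\omega_0$ of orders $C_2\eta$ and $2C_2\eta$. For $C_2\ge C_1$ large, $J'$ lies in $I$ and to the right of $J$. In both cases
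\begin{equation}\label{base}
t_0\in I,\qquad t_0\ge t_1,\qquad a(t_0)\le\tfrac12,\qquad j\,a(t_0)^2\le Cn\delta/p .
\end{equation}

\noindent$\bullet$ {\it Step 4: the range $t<t_0$.}
If $J'=J$, then $\Omega'=3\Omega+\omega_0$, \eqref{diff}, and \eqref{Omega} give
$$(a^2\Omega)'\ge a^2\omega_0-CLn\,aR_1\omega_0\ge\Bigl(\tfrac12a^2-C\frac npR\Bigr)\omega_0 .$$
Integrating and using \eqref{base}, we bound this part of the integral in \eqref{aim}. If $J'\ne J$, then $p'\le3$, and this part is at most $2C_2\eta\le Cn\delta/p$.

\smallskip
\noindent$\bullet$ {\it Step 5: the range $t>t_0$ when $p\le\frac34n$.}
Here $w_{A_0}(t_0)\ge c$. So $\tilde\Omega(t):=\int_t^\infty\omega_0\le Cw_{A_0}\le CL\omega_0$ for $t\ge t_0$. By \eqref{diff}, $(a^2\tilde\Omega)'\le(-\frac12a^2+CnR/p)\,\omega_0$. We integrate, and use \eqref{base} with $j\ge c$.

\smallskip
\noindent$\bullet$ {\it Step 6: the range $t>t_0$ when $p>\frac34n$.}
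Now $\omega_0$ may decay very slowly, and we need the full strength of \eqref{master}. Let $\ell=(1-a)^{1/n}$, which is positive for $t\ge t_0$ because the sets $E_t\cap B_{e^t}$ increase. Put
$$\Phi:=(p-1)\int_\ell^1(s^{-p}-1)s^{n-1}\,ds .$$
Taking $\mu=\ell^n$ and $\lambda=1/\ell$ in \eqref{master}, we get
$$\Phi'/T'\le R-\ell^n\Psi(1/\ell)+p(1-\beta)_+\,\ell^{n-p}(1-\ell^{p-1}).$$
By \eqref{B1}, $\ell^n\Psi(1/\ell)\ge\frac13\ell^{n-p}(1-\ell^{p/2})^2\ge c\,\ell^{n-p}a^2$. Also $1-\ell^{p-1}\le a$, and $p(1-\beta)_+\le C(\sqrt R+R)$ by \eqref{B3}. Hence $\Phi'\le CR-c\,\ell^{n-p}a^2$.

Let $\kappa=\frac{n-p}{p-1}\le1$. If $\ell^{n-p}\le\frac14$, then $\kappa\Phi=\int_{\ell^{n-p}}^1(1-s^{p/(n-p)})\,ds\ge\frac14$. So in all cases
\begin{equation}\label{lyap}
\Phi'-\kappa\Phi\le CR-ca^2 .
\end{equation}
The function $\bar\omega:=\theta^{-n}\omega_0$ is a multiple of $e^{-\kappa t}$. At the mode of $\omega_1$, and hence at $t_1$, we have $e^{-p't}\le C/n$. So $\omega_0\le\bar\omega\le C\omega_0$ on $[t_1,\infty)$. In particular $\bar\omega(t_0)\le C\bar\omega(t_2)\le C\Omega(t_2)\le Cj$. Moreover $\Phi(t_0)\le2a(t_0)^2$, since $a(t_0)\le\frac12$. Multiplying \eqref{lyap} by $\bar\omega$ and integrating, we obtain
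$$\int_{I\cap(t_0,\infty)}a^2\omega_0\le C\delta+Cj\,a(t_0)^2\le Cn\delta/p .$$
This proves \eqref{aim}.
\end{proof}

\subsection{From level sets to gradients}
Let $v=v_{a_*,1,0}>0$ have $\|\nabla v\|_p=1$. Put $\tau=\log r$ and $\varsigma=\log\rho$. Then $|\nabla v|_*^p=g(\tau)$, where now $g(t):=\omega_0(t)/(ne^{nt})$.

\begin{prop}\label{profile}
With the center of Proposition \ref{center},
$$\int\bigl(\sqrt{g(\varsigma)}-\sqrt{g(\tau)}\bigr)^2dm\le C\,\frac{n+p'}n\,\eta .$$
\end{prop}

\begin{proof}
Let $\Lambda(t)=n+p'+np'\theta(t)$. Then $|g'|\le\Lambda g$, $0\le\Lambda'\le p'\Lambda\le\Lambda^2$, and $-\omega_0'/\omega_0=\Lambda-2(n+p')$. Using the truncation $[\,\cdot\,]$, define
$$K(\tau,t):=\bigl[\Lambda(t)(\tau-t)\bigr],\qquad \Gamma(t):=e^{-nt}\int\iota_tK\,dm,\qquad\mathcal G:=\frac1n\int\Lambda\Gamma\,\omega_0\,dt,$$
where $\iota_t=1_{E_t}-1_{B_{e^t}}$. Note that $\iota_tK=|\iota_tK|$, so $0\le\Gamma\le2$.

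\smallskip
\noindent$\bullet$ {\it Step 1: a pointwise bound.}
Let $s$ be $\tau$ or $\varsigma$, and $h=\min\{|\tau-\varsigma|,\frac1{2\Lambda(s)}\}$. Consider the segment of length $h$ that starts at $s$ and points towards the other endpoint. On it, $\Lambda$ and $g$ are comparable to their values at $s$, and $|t-\tau|\ge h/2$ on at least half of it. Hence
$$\biggl|\int_\tau^\varsigma|K(\tau,t)|\Lambda g\,dt\biggr|\ge c\,g(s)\min\{1,\Lambda(s)|\tau-\varsigma|\}^2 .$$
We use this once with $s=\varsigma$, and once with the endpoint at which $g$ is larger. Since $\iota_t(x)\ne0$ exactly when $t$ lies between $\tau$ and $\varsigma$, integration in $x$ gives
\begin{equation}\label{G}
\int\langle K^2V\rangle\,\omega_0\,dt+\int\bigl(\sqrt{g(\varsigma)}-\sqrt{g(\tau)}\bigr)^2dm\le C\mathcal G .
\end{equation}

\noindent$\bullet$ {\it Step 2: the derivative of $\Gamma$.}
The function $\Gamma$ is locally Lipschitz, and $|\partial_tK+\partial_\tau K|\le p'|K|$. So
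$$\Gamma'\le(p'-n)\Gamma+n\langle KV\rangle-e^{-nt}\int\iota_t\,\partial_\tau K\,dm .$$
As $\partial_\tau K\ge0$ and $e^{-nt}\int_{B_{e^t}}\partial_\tau K\,dm\le n$, we always have $\Gamma'\le p'\Gamma+2n$.

For a finer bound, note that $\iota_t\ge\iota_te^t/r$. The divergence theorem for $K\hat x$ then gives
$$-e^{-nt}\int\iota_t\,\partial_\tau K\,dm\le-n\langle K\nu_r\rangle+(n-1)e^{-nt}\int\iota_tK\frac{e^t}r\,dm\le-n\langle K\nu_r\rangle+(n-1)\Gamma+n\gamma .$$
Thus $\Gamma'\le p'\Gamma+n\langle|K||V-1|\rangle+n(D+2\gamma)$. For $\ez\in(0,1)$ we have $|K||V-1|\le\ez K^2V+\frac2\ez(\sqrt V-1)^2$. We use the first bound where $\mathcal E=1$, and the second one with Proposition \ref{propiso}(i) elsewhere. This yields
$$\Gamma'\le p'\Gamma+\ez n\langle K^2V\rangle+C\ez^{-1}n\,\mathcal E .$$

\noindent$\bullet$ {\it Step 3: conclusion.}
We multiply by $\omega_0/n$, integrate by parts, and use \eqref{G}:
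$$\mathcal G\le\frac{3(n+p')}n\int\Gamma\omega_0+C\ez\,\mathcal G+C\ez^{-1}\int\mathcal E\omega_0 .$$
The set $\{\Lambda\ge6(n+p')\}$ contributes at most $\mathcal G/2$ to the first term on the right. On its complement, $\Gamma\le\min\{2,\frac{6(n+p')}n\gamma_1\}\le C\mathcal E$ by Proposition \ref{propiso}(i). Fixing $\ez$ small, we get $\mathcal G\le C\frac{n+p'}n\int\mathcal E\omega_0$. We conclude by Proposition \ref{center} and \eqref{G}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{aniso}}\label{sec:pf}

With the convention on constants of Section \ref{sec:lev}, we show that
\begin{equation}\label{final}
\inf_{v\in\M}\cD(u,v)\le C\,\frac{(n+p')^2}{np}\,\delta(u).
\end{equation}
Together with Remark \ref{sharp}, this gives Theorem \ref{main}, Corollary \ref{cor}, and the lower bound in Theorem \ref{aniso}. We write
$$f=|\nabla u|_*^{p/2},\qquad f_0=|\nabla v|_*^{p/2},\qquad\vartheta=1-\frac{\nabla u\cdot e_v}{|\nabla u|_*}\in[0,2],$$
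so that the integrand in \eqref{dist2} is $(f-f_0)^2+2ff_0\vartheta$. We normalize $S\|u\|_q=1$.

\smallskip
\noindent$\bullet$ {\it The case where $u$ is as in Section \ref{sec:lev}.}
Take $v$ as in Proposition \ref{profile}, so that $\vartheta=1-\nu_r$, and let $f_1=\sqrt{g(\varsigma)}$. By \eqref{B1}, \eqref{PS}, and \eqref{three},
$$\|f-f_1\|_2^2\le2\int\bigl\langle V(V^{-p/2}-1)^2\bigr\rangle\psi^p\,dt+2\Hel(\psi^p,\omega_0)^2\le C\eta .$$
By Proposition \ref{propiso}(i),
$$\langle V\vartheta\rangle\le\min\bigl\{2,\ 2(D+\gamma)+4\langle(\sqrt V-1)^2\rangle\bigr\}\le C\mathcal E,$$
so $\int f_1^2\vartheta\,dm=\int\langle V\vartheta\rangle\,\omega_0\,dt\le C\eta$. With Proposition \ref{profile}, we conclude that
$$\cD(u,v)\le C\int\bigl((f-f_1)^2+(f_1-f_0)^2+f_1^2\vartheta\bigr)dm\le C\,\frac{n+p'}n\,\eta ,$$
which is \eqref{final}. The assumption $\eta\le\eta_0$ can be dropped, since otherwise letting $v\to0$ gives $\inf_v\cD(u,v)\le1+\delta\le C\eta$.

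\smallskip
\noindent$\bullet$ {\it The case $u\ge0$.}
Optimizing the amplitude of $v$ gives
$$\inf_{v\in\M}\cD(u,v)=\|\nabla u\|_p^p-\sup_{v\in\M,\ \|\nabla v\|_p=1}\Bigl(\int f_0\,|\nabla u|_*^{\frac p2-1}\nabla u\cdot e_v\,dm\Bigr)^2 .$$
So both sides of \eqref{final} are continuous on $\dot W^{1,p}$. We approximate $u$ by nonnegative, compactly supported, piecewise affine functions. To these we add $\ez u_0$, where $u_0>0$ is a strictly decreasing, exponentially decaying, locally piecewise affine function of $\max_i|x_i|$. For all but finitely many $\ez>0$ the gradient of the sum is nonzero a.e., and the previous case applies.

\smallskip
\noindent$\bullet$ {\it The general case.}
Replacing $u$ by $-u$ if needed, assume that $M:=\|u_-\|_q^q/\|u\|_q^q\le\frac12$. As in \cite{DEFFL}, concavity controls the negative part:
$$\delta(u)-\delta(u_+)-\delta(u_-)=(1-M)^{p/q}+M^{p/q}-1\ge M^{p/q}(1-M^{p/n})\ge\frac p{2n}M^{p/q}.$$
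Hence $\delta(u_+)\le\delta(u)$ and $\|\nabla u_-\|_p^p=\delta(u_-)+M^{p/q}\le\frac{2n}p\delta(u)$. Since $\cD(u,v)\le2\cD(u_+,v)+2\|\nabla u_-\|_p^p$, \eqref{final} follows.

\smallskip
\noindent$\bullet$ {\it The upper bound in Theorem \ref{aniso}.}
Every $v\in\M$ solves $-\dv(|\nabla v|_*^{p-1}e_v)=S^p\|v\|_q^{p-q}|v|^{q-2}v$. By the inequalities of H\"older and Young,
$$p\int|\nabla v|_*^{p-1}\nabla u\cdot e_v\,dm\le S^p\|u\|_q^p+(p-1)\|\nabla v\|_p^p .$$
Using \eqref{B1} and $f^2+f_0^2=(f-f_0)^2+2ff_0$, we deduce that
$$\delta(u)\le\int\Bigl(f_0^2\,\Psi\Bigl(\frac{|\nabla u|_*}{|\nabla v|_*}\Bigr)+p|\nabla u|_*|\nabla v|_*^{p-1}\vartheta\Bigr)dm\le p\int\bigl((f-f_0)^2+(f^2+f_0^2)\vartheta\bigr)dm\le3p\,\cD(u,v).$$
This completes the proofs.\qed

\appendix

\section{Tail and Hardy estimates}

\begin{lem}\label{lemA}
Let $0<A<n$, $G_A=e^{-W}$, and $A_*=\min\{A,n-A\}$.

\noindent(i) We have $w_A\bigl(|W'|+\sqrt{W''}\bigr)\le CG_A$ and $|W'|+\sqrt{W''}\ge cp'\min\{A_*,\sqrt{A_*}\}$.

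\noindent(ii) If $T:\R\to\R$ is Lipschitz and $|T'-1|\le\frac12$, then for some $t_0$
$$\Hel\bigl(T_\#G_A,G_A(\cdot-t_0)\bigr)^2\le C\int(T'-1)^2G_A .$$
\end{lem}

\begin{proof}
By rescaling $t$ we may replace $p'$ by $1$. Write $G=G_A$.

(i) Convexity of $W$ gives $w_A|W'|\le G$. Fix $t$ and let $\ell=\sqrt{W''(t)}$. We may assume that $|W'(t)|\le\ell/4$ and, by symmetry, that $\theta(t)\le\frac12$. Then $\theta(t)\le\ell$, and
$$W'(t+s)-W'(t)=\frac{\ell^2(e^s-1)}{1+\theta(t)(e^s-1)}\ge\frac\ell2\qquad\text{for }s\ge\frac1\ell .$$
Thus $W'\ge-\ell/4$ on $[t,t+1/\ell]$ and $W'\ge\ell/4$ afterwards. So $\int_t^\infty G\le CG(t)/\ell$. The second claim follows from $W''\ge\frac n2\min\{\theta,1-\theta\}\ge\frac12(A_*-|W'|)$.

(ii) The function $\varphi=\theta-\frac{A+1}{n+2}$ has a single zero $t_*$, and solves $-\varphi''+W'\varphi'=\frac{n+2}nW''\varphi$. Let $\xi$ be Lipschitz with $\xi(t_*)=0$. Expanding $\int(\xi'-\xi\varphi'/\varphi)^2G\ge0$ gives $\int W''\xi^2G\le\int\xi'^2G$. Since $\int W'^2\xi^2G=\int(W''\xi^2+2W'\xi\xi')G$, we obtain
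\begin{equation}\label{hardy}
\int W'^2\xi^2G\le6\int\xi'^2G .
\end{equation}
Now take $\xi(t)=T(t)-t-t_0$, with $t_0$ chosen so that $\xi(t_*)=0$. For $s\in[0,1]$ put $T_s=\mathrm{id}+s\xi$ and $g_s=\sqrt{T_s'\,G(T_s)}$. The distance to be estimated is $\|g_1-g_0\|_2$, and $2\partial_sg_s=(\xi'/T_s'-\xi W'(T_s))g_s$. Applying \eqref{hardy} to $\xi\circ T_s^{-1}$, we get
$$\|\partial_sg_s\|_2\le C\|\xi'g_s\|_2\le C\|\xi'g_0\|_2+C\|g_s-g_0\|_2 .$$
Gronwall's lemma concludes the proof.
\end{proof}

\section{Numerical inequalities}

\begin{lem}
For $p>1$ and $s>0$,
\begin{gather}
\tfrac1{p'}(s^{p/2}-1)^2\le\Psi(s)\le p\,(s^{p/2}-1)^2,\label{B1}\\
s\,\Psi(1/s)\ge(p-1)(\sqrt s-1)^2,\label{B2}\\
(1-s)_+\le C\sqrt{\frac{\Psi(s)}{p(p-1)}}+C\,\frac{\Psi(s)}p .\label{B3}
\end{gather}
If $p\ge2$, then \eqref{B3} holds with $|1-s|$ on the left.
\end{lem}

\begin{proof}
The weighted AM--GM inequality gives
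\begin{align*}
\Psi(s)-(s^{p/2}-1)^2&=2s^{p/2}+(p-2)-ps\ge0&&\text{if }p\ge2,\\
\Psi(s)-(p-1)(s^{p/2}-1)^2&=(2-p)s^p+2(p-1)s^{p/2}-ps\ge0&&\text{if }p\le2,\\
p(s^{p/2}-1)^2-\Psi(s)&=(p-1)s^p+ps+1-2ps^{p/2}\ge0 .
\end{align*}
This proves \eqref{B1}. For \eqref{B2}, use $s^{1-p}\ge1-(p-1)\log s$ and $s-1-\log s\ge(\sqrt s-1)^2$.

Finally, $\Psi(1)=\Psi'(1)=0$. We have $\Psi''\ge c\,p(p-1)$ on $(0,1]$ if $p\le2$, and on $[1-\frac1p,\infty)$ if $p\ge2$. In the remaining case $p\ge2$ and $s<1-\frac1p$, convexity gives $\Psi(s)\ge c\,p(1-s)$.
\end{proof}

\end{document}
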